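\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rmq}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cp}{\operatorname{Cap}}

\begin{document}
\title{Wiener's criterion for all hypoelliptic diffusions\\ of H\"ormander type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tardif found the leading singularity of the Green function of an equiregular hypoelliptic diffusion, and deduced a Wiener criterion for Dudley's diffusion, valid for subsets of a cone. Under H\"ormander's condition alone, we first give the complete expansion of the Green function at any point. We then prove the Wiener criterion, in the form of Evans and Gariepy and with a quantitative bound, for every such diffusion and every Borel set.
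\end{abstract}

\tableofcontents

\section{Introduction}

Dudley's relativistic diffusion \cite{Dud} lifts to a left invariant diffusion on the Poincar\'e group. Its generator has the form
\begin{equation}\label{op}
\Op=\frac12\sum_{i=1}^m X_i^2+X_0 ,
\end{equation}
and the drift $X_0$ plays an essential part. Tardif \cite{Tar} asked which sets this process enters immediately. Extending work of Ben Arous and Gradinaru \cite{BAG}, he showed that the rescaled Green function of \eqref{op} converges to that of a tangent process, provided the brackets have constant ranks and these ranks satisfy some further conditions. For Dudley's diffusion he derived a Poincar\'e cone condition, and a Wiener criterion for sets lying in a cone on which the Green function is comparable to a power of the distance.

Without drift such a comparison holds in all directions, and the Wiener criterion is known \cite{NS,BAG}. With a drift the Green function may vanish at points arbitrarily close to its pole, and annuli have to be replaced by level sets. Evans and Gariepy \cite{EG} proved the resulting criterion for the heat equation, by means of a strong Harnack inequality. Their method was carried over to uniformly parabolic operators with regular coefficients \cite{GL,FGL} and to the Heisenberg group \cite{GS}. For Kolmogorov operators and for evolution operators with Gaussian bounds, tests of Landis type were obtained in \cite{KLT,TU}. They involve potentials of much thicker shells, and \cite{KLT} records the Evans--Gariepy criterion as an open problem. Garofalo \cite{Gar} has just solved it for Kolmogorov operators with constant diffusion matrix and linear drift, using their explicit Gaussian kernel. Also very recently, Kim \cite{Kim} made the criterion for the heat equation quantitative, and Jung, Kim and Lee \cite{JKL} sharpened the tests that follow from two-sided Gaussian bounds. These works depend on an explicit kernel or on Gaussian estimates, and none applies to a general operator \eqref{op}.

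In this article we assume only H\"ormander's condition. In Section \ref{sec2} we remove both geometric assumptions from Theorem 1 of \cite{Tar}, and replace its limit by a complete expansion (Theorem \ref{thm1}). Section \ref{sec3} contains the main result, the Evans--Gariepy criterion for every operator \eqref{op} and every Borel set (Theorem \ref{thm2}). It holds at every point in dimension $n\ge3$. In dimension $2$ it holds at every point where $\Op$ is not elliptic, the elliptic case being classical. It comes with an exponential estimate (Theorem \ref{thm3}). Thus it contains the criteria of \cite{EG,Gar}, and it covers heat operators on all Carnot groups as well as arbitrary sets in the Poincar\'e group. The proof uses no Harnack inequality and no lower bound on the Green function. The new ingredient, Proposition \ref{key}, says that the diffusion, once it sits on a high level of the Green function, has almost no advantage in reaching a set on a much lower level.

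\section{Expansion of the Green function for a general hypoelliptic diffusion}\label{sec2}

Let $X_0,\dots,X_m$ be smooth vector fields on a manifold $\mathcal M$ of dimension $n\ge2$, and suppose that
\begin{equation}\label{H}\tag{H}
\mathrm{Lie}(X_0,\dots,X_m)|_y=T_y\mathcal M\qquad\text{for all }y\in\mathcal M .
\end{equation}
Let $(x_t)$ be the diffusion generated by \eqref{op}, and $\Op^*$ the adjoint of $\Op$ for a smooth positive density $dy$. Fix a point $x$ and an open neighbourhood $U$ of $x$, with exit time $\tau$. We suppose that the mean time spent before $\tau$ in any compact subset of $U$ is a bounded function of the starting point. This is true when $U$ is small (see \S\ref{appB}). The occupation measure up to $\tau$ has a density $G$, the Green function. It is smooth off the diagonal and satisfies $\Op^*G(x,\cdot)=-\delta_x$, see \cite{Hor,Bony}.

\begin{thm}\label{thm1}
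Assume \eqref{H}, and let $Q$ be the graded dimension at $x$. There are functions $a_k\in C^\infty(\R^n\setminus\{0\})$ and polynomials $p_k$, both homogeneous of degree $2-Q+k$, such that for all $M\ge0$ and $\beta\in\mathbb N^n$, as $u\to0$,
\begin{equation}\label{exp}
\partial^\beta\Big[G(x,\varphi_x(u))-\sum_{k<M}\big(a_k(u)+p_k(u)\log|u|\big)\Big]
=O\Big(|u|^{2-Q+M-w(\beta)}\log\frac1{|u|}\Big).
\end{equation}
We have $p_k=0$ if $k<Q-2$ or if $Q$ is odd. If $Q\ge3$, the tangent process has a Green function $g$ with pole $0$, we have $a_0=g/J_x(0)$, and for $y$ near $x$
\begin{equation}\label{rate}
\Big|\,G(x,y)\,|y|_x^{Q-2}-\frac{g(\theta_x(y))}{J_x(0)}\Big|\le C\,|y|_x .
\end{equation}
\end{thm}

The notation is explained below and the proof is in the appendix. It is modelled on the construction of parametrices from kernels that are homogeneous up to smooth errors, familiar in the equiregular setting \cite{BeG,EY}. At singular points, heat kernel expansions are proved in \cite{CHT} under the strong H\"ormander condition, and a general pseudodifferential calculus is built in \cite{AMY}.

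\begin{rmq}
Theorem 1 of \cite{Tar} states, under its Assumptions 1 and 2, that the left side of \eqref{rate} tends to $0$. The rate in \eqref{rate} is optimal: for $\frac12\Delta+\partial_1$ on $\R^3$ we have $G(0,y)=e^{y_1-\|y\|}/(2\pi\|y\|)$. Having a power rate will matter in Theorem \ref{thm2}.
\end{rmq}

\subsection{Triangular basis and homogeneous norm}

For $J=(j_1,\dots,j_l)$ put $X^J=[X_{j_1},[\dots,X_{j_l}]\dots]$, and let $\|J\|$ be $l$ plus the number of zeros in $J$. Fix $\nu\ge2$ such that the $X^J$ with $\|J\|\le\nu$ span near $x$. Choose $J_1,\dots,J_n$ so that, for every $k$, the vectors $X^{J_i}(x)$ with $\|J_i\|\le k$ form a basis of $\mathrm{Vect}\{X^J(x):\|J\|\le k\}$. Nothing is required at other points. Set
\[
w_i=\|J_i\|,\qquad Q=\sum_i w_i,\qquad w(\beta)=\sum_i\beta_iw_i,\qquad
\varphi_x(u)=\exp\Big(\sum_i u_iX^{J_i}\Big)(x).
\]
The map $\varphi_x$ is a chart near $x$, in which we write $dy=J_x(u)\,du$. Note that $Q\ge3$ unless $n=2$ and $\Op$ is elliptic at $x$.

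Homogeneity refers to the dilations $T_\eps u=(\eps^{w_i}u_i)_i$, $\eps>0$. We use the homogeneous norm $|u|=(\sum_i u_i^{2q/w_i})^{1/2q}$ with $q=w_1\cdots w_n$, which is smooth off $0$. For $y=\varphi_x(u)$ put $|y|_x=|u|$ and $\theta_x(y)=T_{1/|u|}u$. Estimate \eqref{rate} carries over at once to any other homogeneous norm.

\subsection{Tangent process}

Give the operator $u^\gamma\partial^\beta$ the degree $w(\gamma)-w(\beta)$. The following lemma is classical (see \cite{Her}). We prove it in the appendix for completeness.

\begin{lem}\label{priv}
In the chart $\varphi_x$, every term of the Taylor series of $X^J$ has degree at least $-\|J\|$.
\end{lem}

Let $\hat X_j$ be the part of $X_j$ of degree $-1$ if $j\ge1$, and of degree $-2$ if $j=0$. The bracket $\hat X^J$ is the part of $X^J$ of degree $-\|J\|$, so $\hat X^{J_i}(0)=\partial_i$. Hence the $\hat X_j$ satisfy \eqref{H} near $0$, and everywhere by homogeneity.

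The \emph{tangent process} $(u_t)$ is the diffusion started at $0$ with generator $\hat\Op=\frac12\sum_{i\ge1}\hat X_i^2+\hat X_0$. It does not explode, because the $i$-th component of $\hat X_j$ involves only coordinates of weight less than $w_i$. By Lemma \ref{priv}, the vector fields driving
\[
v^\eps_t=T_{1/\eps}\,\varphi_x^{-1}(x_{\eps^2t}),\qquad x_0=x,
\]
converge to the $\hat X_j$ in $C^\infty_{\rm loc}$. So $v^\eps$ converges in law to $u$, locally uniformly in time. In particular $(u_t)$ has the law of the tangent process of \cite{Tar} when the latter is defined.

\section{A Wiener criterion and a Poincar\'e cone condition}\label{sec3}

From now on $Q\ge3$. We also suppose that $\Op^*1\le0$ on $U$. For small $U$ this is achieved by a suitable choice of $dy$ (see \S\ref{appB}).

\subsection{Capacities and a priori estimates}

The operator $\Op^*$ generates a diffusion $\hat x_t$, killed at rate $-\Op^*1$, and objects attached to it carry a hat. For an open set $\Omega\subset U$, let $\tau_\Omega$ be the exit time and $G_\Omega$ the Green function. For a Borel set $F$ put
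\[
\sigma_F=\inf\{t>0:x_t\in F\},\qquad e_F^\Omega(z)=\Prob_z(\sigma_F<\tau_\Omega).
\]
We drop $\Omega$ when $\Omega=U$. The point $x$ is \emph{regular} for $F$ if $\Prob_x(\sigma_F=0)=1$. A locally bounded function is \emph{harmonic}, or \emph{coharmonic}, if it has the mean value property for $x_t$, or for $\hat x_t$. By hypoellipticity this means that it is a smooth solution of $\Op f=0$, or of $\Op^*f=0$. For bounded $f$, the function $z\mapsto\E_z f(x_{\tau_\Omega})$ is harmonic in $\Omega$.

The two processes killed outside $\Omega$ are in duality. We use the following standard facts, and their duals \cite[Chapter VI, \S\S1 and 4]{BG}.
\begin{itemize}
\item[(D1)] The function $h:=G(x,\cdot)$ is excessive for $\hat x_t$, and coharmonic off $x$.
\item[(D2)] (Hunt's identity.) $\E_z[G_\Omega(x_{\sigma_F},\zeta);\sigma_F<\tau_\Omega]=\hat\E_\zeta[G_\Omega(z,\hat x_{\hat\sigma_F});\hat\sigma_F<\hat\tau_\Omega]$.
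\item[(D3)] If $F\Subset\Omega$, there is a unique finite measure $\mu_F^\Omega$, carried by $\bar F$, such that $e^\Omega_F(z)=\int G_\Omega(z,\zeta)\,\mu^\Omega_F(d\zeta)$ for all $z\in\Omega$.
\end{itemize}
The capacity $\Cp(F)$ is the total mass of $\mu_F$.

Let $\rho$ be the distance of Nagel, Stein and Wainger \cite{NSW}. Thus $\rho(y,z)$ is the infimum of those $r$ for which a path $\phi:[0,1]\to\mathcal M$ joins $y$ to $z$ with $\phi'=\sum_{\|J\|\le\nu}c_J(t)X^J(\phi)$ and $|c_J|<r^{\|J\|}$. Let $D(y,r)$ be the open ball for $\rho$, and $V(y,r)$ its volume.

\begin{prop}\label{apriori}
There are constants $r_*,A,C>0$, $N\ge Q$ and $\alpha\in(0,1]$ such that $D(x,2r_*)\Subset U$ and the following holds for $y\in D(x,r_*)$ and $0<r\le R\le r_*$.
\begin{itemize}
\item[\rm(P1)] $V(y,R)\le C(R/r)^NV(y,r)$.
\item[\rm(P2)] Both processes leave $D(y,r)$ in mean time at most $Cr^2$, from any starting point.
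\item[\rm(P3)] If $Ar\le r_*$, $F\subset D(y,r)$ and $\Omega\supset D(y,Ar)$, then $\mu^\Omega_F$ and $\hat\mu^\Omega_F$ have mass at most $CV(y,r)/r^2$.
\item[\rm(P4)] If $f$ is harmonic or coharmonic in $D(y,r)$, then in this ball
\[
|f(z)-f(y)|\le C\big(\rho(y,z)/r\big)^\alpha\sup_{D(y,r)}|f| .
\]
\item[\rm(P5)] $V(x,r)\le Cr^Q$, and $h(z)\le C\min(\rho(x,z),r_*)^{2-Q}$ for $z\in U\setminus\{x\}$.
\end{itemize}
Moreover $\rho(x,y)$ is comparable to $|y|_x$.
\end{prop}

The proof is in the appendix. It gives $\alpha=1$, but we keep $\alpha$ general in view of Remark \ref{last}.

For $F,W\Subset\Omega$ with $W$ open, Fubini's theorem gives
\[
\mu_F^\Omega(W)\le\int\hat e^\Omega_W\,d\mu^\Omega_F=\int e^\Omega_F\,d\hat\mu^\Omega_W ,
\]
with equality if $\bar F\subset W$. So $\Cp$ is monotone and subadditive. By (P3) and (P5),
\begin{equation}\label{capball}
\Cp(D(x,r))\le Cr^{Q-2}
\end{equation}
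for small $r$, and similarly for $\hat\mu^\Omega_{D(x,r)}$. Letting $W$ shrink to $x$, we see that no $\mu^\Omega_F$ charges $x$. In particular $e_{\{x\}}=0$. By symmetry, \emph{neither process visits $x$ at a positive time}. Since $h$ is continuous off $x$, (D3) now gives
\begin{equation}\label{basic}
\eta'\Cp(F)\le e_F(x)\le\eta\Cp(F)\qquad\text{if }\eta'\le h\le\eta\text{ on }F\setminus\{x\}.
\end{equation}
Likewise, if $h\le\eta$ on $F'\subset U\setminus\{x\}$, then (D2) and (D3) give
\begin{equation}\label{back}
\E_x\big[e_F(x_{\sigma_{F'}});\sigma_{F'}<\tau\big]
=\int\hat\E_\zeta\big[h(\hat x_{\hat\sigma_{F'}});\hat\sigma_{F'}<\hat\tau\big]\,\mu_F(d\zeta)\le\eta\Cp(F).
\end{equation}

\subsection{The Wiener criterion}\label{secW}

Fix $\lambda\in(0,1)$. For a Borel set $B$ put
\[
B_k=\{y\in B\cap U\setminus\{x\}:\ \lambda^{-k}\le G(x,y)<\lambda^{-k-1}\},\qquad
\omega_k=\lambda^{-k}\Cp(B_k).
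\]
Let $r_k=\lambda^{k/(Q-2)}$, and let $\tau_k$ be the exit time from $D(x,r_k)$. By (P5) and \eqref{capball} there are $k_0\ge0$ and $C_0$, independent of $B$, such that
\begin{equation}\label{slices}
B_k\subset D(x,Cr_k)\quad\text{and}\quad\omega_k\le C_0\qquad\text{for }k\ge k_0 .
\end{equation}

\begin{thm}[Wiener criterion]\label{thm2}
Assume \eqref{H} and $Q\ge3$, and let $B$ be any Borel set. Then $x$ is regular for $B$ if and only if
\[
\sum_{k\ge k_0}\lambda^{-k}\Cp(B_k)=\infty .
\]
The same holds if the slices are defined with $g\circ\varphi_x^{-1}$ in place of $G(x,\cdot)$.
\end{thm}

Another density $dy$ changes $h$ and the capacities near $x$ by factors bounded above and below. By subadditivity this does not affect the convergence of the series, so the criterion holds for every smooth positive density.

\begin{thm}[Quantitative form]\label{thm3}
There are $c,C>0$, independent of $B$, such that for $k_0\le j\le l$ and $S=\sum_{k=j}^l\omega_k$,
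\begin{gather}
\frac{S}{S+C}\le\Prob_x\big(\sigma_{B_j\cup\dots\cup B_l}<\tau\big)\le\frac S\lambda ,\label{two}\\
\Prob_y(\tau_j<\sigma_B)\le Ce^{-cS}\qquad\text{whenever }\rho(x,y)\le r_l .\label{mazya}
\end{gather}
\end{thm}

When $B$ is the complement of a domain, \eqref{mazya} gives a modulus of continuity at $x$ for the solution $y\mapsto\E_yf(x_{\sigma_B})$ of the Dirichlet problem. For the heat equation such an estimate is due to Kim \cite{Kim}.

Both theorems rest on the following comparison.

\begin{prop}\label{key}
There are $\gamma,C>0$ with the following property. If $\eta\ge1$ and $h\le\eta$ on a Borel set $F\subset U\setminus\{x\}$, then for every $y\ne x$ with $h(y)>0$,
\[
e_F(y)\le e_F(x)+C\big(\eta/h(y)\big)^\gamma .
\]
\end{prop}

The idea is this. Below a certain scale $r_0$, the function $h$ stays above $h(y)/2$ around $y$. Above that scale, its supremum must grow like a power of the radius, by (P4). By duality, a large value of $h$ near $y$ makes it unlikely that the process meets small values at a somewhat larger scale. The growth makes these probabilities summable over all scales.

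In the next two proofs $\tau(R)$ is the exit time from $D(y,R)$, and $M(r)=\sup_{D(y,r)}h$.

\begin{lem}\label{onescale}
Let $y\ne x$, $h(y)>0$, $\eta>0$ and $0<r\le\rho(x,y)/3$. If $\rho(x,y)$ and $R$ are smaller than a fixed constant, then
\[
\Prob_y\Big(h(x_t)\le\eta\text{ for some }t\in[\tau(R),\tau(2R)]\Big)
\le C\Big(\frac rR\Big)^\alpha+C\,\frac{\eta}{M(r)}\Big(\frac Rr\Big)^N .
\]
\end{lem}

\begin{proof}
Call the probability $p$. We may assume that $2r\le R$.

We first find a ball on which $h$ is large, by the usual device of maximising against a weight. Let $z_0$ maximise $h(z)(2r-\rho(y,z))^N$ on $\{\rho(y,z)\le2r\}$, and put $s=2r-\rho(y,z_0)$. Then $h(z_0)s^N\ge M(r)r^N$, and $h\le2^Nh(z_0)$ on $D(z_0,s/2)$. By (P4), $h\ge a:=h(z_0)/2$ on a ball $O=D(z_0,cs)\subset D(y,2r)$, where $c>0$ is a constant. By (P1),
\begin{equation}\label{mass}
a\,\mathrm{Vol}(O)\ge c'h(z_0)(s/r)^NV(y,r)\ge c'M(r)V(y,r).
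\end{equation}

Let $\Omega=D(y,3AR)$, and let $F$ be the open set $\{z\in D(y,3R)\setminus\{x\}:h(z)<2\eta\}$. The function $v(z)=\E_z\,e_F^\Omega(x_{\tau(R)})$ is harmonic in $D(y,R)$. It satisfies $v\le e_F^\Omega\le1$ and $v(y)\ge p$. So (P4) gives
\begin{equation}\label{low}
e_F^\Omega\ge p-C(r/R)^\alpha\qquad\text{on }O .
\end{equation}

On the other hand, $\int_OG_\Omega(z,\zeta)\,dz$ is the mean time that $\hat x_t$, started at $\zeta$, spends in $O$ before leaving $\Omega$. Since $h(\hat x_t)$ is a nonnegative supermartingale, this process reaches $O$ with probability at most $h(\zeta)/a$. By (P2) the mean time is therefore at most $CR^2h(\zeta)/a$. Integrate against $\mu_F^\Omega$, which is carried by $\{h\le2\eta\}$ and has mass at most $CV(y,R)/R^2$ by (P3). We get
\[
\int_Oe^\Omega_F(z)\,dz\le C\,\frac\eta a\,V(y,R).
\]
Together with \eqref{mass}, \eqref{low} and (P1), this proves the lemma.
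\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $\eps=\eta/h(y)$, which we may assume small, and $\delta=\rho(x,y)$. Let
\[
\kappa=\frac{\alpha}{N+2\alpha},\qquad K=\eps^{-\kappa/(N+2\alpha)} .
\]
Since $h(y)\ge1/\eps$, (P5) gives $\delta\le C\eps^{1/(Q-2)}$. As $N\ge Q$, the radius $K\delta$ is small when $\eps$ is.

Let $r_0>0$ be the supremum of those $r\le\delta/3$ for which $h>h(y)/2$ on $D(y,r)$. We claim that
\begin{equation}\label{growth}
M(r)\ge c\,h(y)\,(r/r_0)^\alpha\qquad\text{for }0<r\le\delta/3 .
\end{equation}
For $r\le2r_0$ this follows from $M(r)\ge h(y)$. If $2r_0<r\le\delta/3$, some $z\in D(y,2r_0)$ has $h(z)\le h(y)/2$. Then (P4) in $D(y,r)$ gives $h(y)/2\le C(r_0/r)^\alpha M(r)$, as claimed.

Started at $y$, the process does not meet $\{h\le\eta\}$ before $\tau(r_0)$. For each $i\ge0$ with $2^ir_0\le K\delta$, apply Lemma \ref{onescale} with
\[
R=2^ir_0,\qquad r=\frac{\theta R}{3K}\le\frac\delta3,\qquad\text{where }\theta^{N+2\alpha}=\eps\,2^{-i\alpha}.
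\]
By \eqref{growth}, the probability of meeting $\{h\le\eta\}$ during $[\tau(R),\tau(2R)]$ is at most
\[
C\theta^\alpha+C\eps\,2^{-i\alpha}(K/\theta)^{N+\alpha}\le CK^{N+\alpha}\theta^\alpha=CK^{N+\alpha}\eps^\kappa\,2^{-i\alpha\kappa}.
\]
These time intervals cover $[\tau(r_0),\tau(K\delta)]$. Summing over $i$,
\[
\Prob_y\big(\sigma_F\le\tau(K\delta)\big)\le CK^{N+\alpha}\eps^\kappa=CK^{-\alpha}.
\]
Finally, $v(z)=\E_z\,e_F(x_{\tau(K\delta)})$ is harmonic in $D(y,K\delta)$, a ball which contains $x$, and $v\le e_F\le1$. By the Markov property and (P4),
\[
e_F(y)\le CK^{-\alpha}+v(y)\le CK^{-\alpha}+v(x)\le CK^{-\alpha}+e_F(x).
\]
Since $K^{-\alpha}=\eps^{\kappa^2}$, we may take $\gamma=\kappa^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Write $\sigma_k=\sigma_{B_k}$ and $\pi_k=\Prob_x(\sigma_k<\tau)$. By \eqref{basic}, $\omega_k\le\pi_k\le\omega_k/\lambda$, which gives the upper bound in \eqref{two}.

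For the lower bound we use second moments, following Lamperti \cite{Lam}. By \eqref{basic} and \eqref{capball}, $\Prob_x(\sigma_k=0)\le C\lambda^{-k-1}r^{Q-2}$ for all small $r$. So $\sigma_k>0$ almost surely, and on $\{\sigma_k<\tau\}$ we have $x_{\sigma_k}\ne x$ and $\lambda^{-k}\le h(x_{\sigma_k})\le\lambda^{-k-1}$. Let $k\ge i+2$, so that $\sigma_i\ne\sigma_k$ when both are less than $\tau$. The strong Markov property, with Proposition \ref{key} for the first line and \eqref{back} for the second, gives
\begin{align*}
\Prob_x(\sigma_k<\sigma_i<\tau)&\le\pi_k\big(\pi_i+C\lambda^{\gamma(k-i)}\big),\\
\Prob_x(\sigma_i<\sigma_k<\tau)&\le\lambda^{-i-1}\Cp(B_k)\le\lambda^{k-i-1}\pi_k .
\end{align*}
For $k=i+1$ we bound the probability of hitting both slices by $\pi_k$. Let $Z$ be the number of slices $B_j,\dots,B_l$ hit before $\tau$. Summing, $\E Z^2\le(\E Z)^2+C\,\E Z$. Since $\E Z\ge S$,
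\[
\Prob_x(Z\ge1)\ge\frac{(\E Z)^2}{\E Z^2}\ge\frac S{S+C}.
\]

We deduce \eqref{mazya} by grouping the slices into blocks; compare \cite{Kim}. We claim that there are an integer $L$ and $c_1>0$ such that, for $a\ge k_0$,
\begin{equation}\label{block}
\sum_{k=a+2L}^{b-2L}\omega_k\ge1\quad\Longrightarrow\quad\Prob_z(\sigma_B<\tau_a)\ge c_1\ \text{ whenever }\rho(x,z)\le r_b .
\end{equation}
Let $F$ be the union of the slices in this sum. By \eqref{two}, $e_F(x)\ge1/(1+C)$. Start the process at $x$.
\begin{itemize}
\item By \eqref{basic} and \eqref{capball}, it visits $F$ during $(0,\tau_{b-L}]$ with probability at most $C\lambda^{-(b-2L)}r_{b-L}^{Q-2}=C\lambda^L$.
\item For large $L$ we have $F\Subset D(x,r_a)$, by \eqref{slices}. Apply \eqref{back} with $F'=\partial D(x,r_a)$, and use (P5). The process visits $F$ during $[\tau_a,\tau)$ with probability at most $C\lambda^{-a}\Cp(F)\le C\lambda^{2L}$.
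\end{itemize}
Let $v(z)$ be the probability, from $z$, of visiting $F$ during $(\tau_{b-L},\tau_a)$. It is harmonic in $D(x,r_{b-L})$. So for $\rho(x,z)\le r_b$, (P4) gives
\[
v(z)\ge v(x)-C\lambda^{\alpha L/(Q-2)}\ge\frac1{1+C}-C\lambda^L-C\lambda^{\alpha L/(Q-2)} .
\]
This proves \eqref{block} for $L$ large.

Put $C_1=4LC_0+1$. By \eqref{slices}, $[j,l]$ contains $p\ge S/(C_1+C_0)-1$ disjoint intervals $[a,b]$ with $\sum_a^b\omega_k\ge C_1$, and each satisfies the hypothesis of \eqref{block}. Apply the strong Markov property at the times $\tau_a$, from the smallest ball to the largest. We obtain $\Prob_y(\tau_j<\sigma_B)\le(1-c_1)^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If the series diverges, \eqref{mazya} gives $\sigma_B\le\tau_j$ almost surely under $\Prob_x$, for every $j$. The process does not stay at $x$, so $\tau_j\downarrow0$ and $x$ is regular.

Suppose that the series converges. The set $B\cap D(x,r)$ is covered by $\{x\}$, the $B_k$ with $k\ge j$, and $D(x,r)\cap\{h<\lambda^{-j}\}$. By \eqref{basic} and \eqref{capball},
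\[
\Prob_x(\sigma_B=0)\le\lambda^{-1}\sum_{k\ge j}\omega_k+C\lambda^{-j}r^{Q-2}.
\]
Letting $r\to0$ and then $j\to\infty$, we find that this probability is $0$.

For the last assertion, \eqref{rate} says that $h$ and $g\circ\varphi_x^{-1}/J_x(0)$ differ by at most $C\rho(x,\cdot)^{3-Q}$ near $x$. Let $k$ be large, and let $y$ lie in the $k$-th slice of one of the two families. Then either $y$ lies in a slice of the other family whose index is within a constant of $k$, or $\rho(x,y)^{Q-3}\le C\lambda^k$. The second case is impossible if $Q=3$. If $Q>3$, it confines $y$ to a ball of capacity at most $C\lambda^{k(Q-2)/(Q-3)}$, and $\sum_k\lambda^{-k}\lambda^{k(Q-2)/(Q-3)}<\infty$. By subadditivity the two series converge or diverge together.
\end{proof}

\subsection{The cone condition and the relativistic diffusion}

A \emph{homogeneous cone} with vertex $x$ is the image under $\varphi_x$ of the part near $0$ of a set $\Gamma\subset\R^n\setminus\{0\}$ invariant under the dilations. The cone condition becomes an equivalence.

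\begin{cor}[Poincar\'e cone condition]\label{cone}
Let $\Gamma$ be open. The vertex $x$ is regular for the cone if and only if $g$ does not vanish identically on $\Gamma$.
\end{cor}

\begin{proof}
If $g=0$ on $\Gamma$, the slices defined by $g$ are empty, and Theorem \ref{thm2} applies. The other direction is the usual scaling argument (compare \cite{FH}). We have $\Prob(u_t\in\Gamma)>0$ for some $t>0$. So the cone is entered before time $\eps^2t$ with probability at least $\Prob(v_t^\eps\in\Gamma)$, which stays bounded below as $\eps\to0$. Blumenthal's zero-one law concludes.
\end{proof}

Now let $\mathcal M=SO_0(1,d)\ltimes\R^{1,d}$. Let $X_1,\dots,X_d$ be the left invariant fields generated by the boosts, and $X_0$ the one generated by time translation. This is the lift of Dudley's diffusion studied in \cite[\S3]{Tar}. The group is unimodular, so $\Op^*1=0$ for Haar measure. The time coordinate in $\R^{1,d}$ increases at rate at least $1$, so we may take $U=\mathcal M$. A triangular basis consists of the $X_i$, $X_0$, the $[X_i,X_j]$ and the $[X_i,X_0]$. We write $(u_i,u_0,u_{ij},u_{i0})$ for the corresponding coordinates, and $Q=d^2+3d+2$. As computed in \cite{Tar}, the tangent process is
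\[
\Big(b^i_t,\quad t,\quad \tfrac12\int_0^t(b^i\,db^j-b^j\,db^i),\quad \tfrac12\int_0^t(b^i\,ds-s\,db^i)\Big),
\]
where $b$ is a $d$-dimensional Brownian motion.

\begin{cor}
For this diffusion, Theorems \ref{thm2} and \ref{thm3} hold at every point and for every Borel subset of the Poincar\'e group. The vertex of an open homogeneous cone is regular for it if and only if $\Gamma$ meets $\{u_0>0\}$.
\end{cor}

\begin{proof}
By Corollary \ref{cone}, it suffices to see that the tangent process at time $t$ has support $\{u_0=t\}$. Choose a path $b$ with prescribed $b_t$ and $\int_0^tb\,ds$. Inserting loops of very short duration adjusts the areas at will, and changes $\int_0^tb\,ds$ as little as we like. The Stroock--Varadhan support theorem concludes.
\end{proof}

\begin{rmq}\label{last}
\begin{itemize}
\item If $B$ lies in a cone whose unit section is a compact subset of $\{g>0\}$, each slice meets a bounded number of homogeneous annuli, and conversely. This is the situation treated in \cite{Tar}.

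\item Apart from the last assertion of Theorem \ref{thm2}, \S\ref{secW} uses only continuity of paths, {\rm(D1)--(D3)} and {\rm(P1)--(P5)}. These also hold for $\mathrm{div}(a\nabla)-\partial_t$ on $\R^{n-1}\times\R$, with $a$ uniformly elliptic and merely bounded measurable, $\rho$ the parabolic distance and $Q=n+1$. Indeed, Aronson's Gaussian bounds \cite{Aro} provide a dual pair of continuous Feller processes and give {\rm(P5)}, while {\rm(P1)} and {\rm(P2)} are obvious. For $A$ large, they also show that the kernel killed outside $D(y,Ar)$ is at least $cr^{1-n}$, between points of $D(y,2r)$ whose time lag lies in $[r^2,3r^2]$. Evaluating $e_F^\Omega\le1$ at one point then gives {\rm(P3)}, and Nash's oscillation argument gives {\rm(P4)}. So the criterion holds for such an operator, with the level sets of its own fundamental solution. The necessary and the sufficient conditions of \cite{JKL} are more explicit, but in general they do not coincide.
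\end{itemize}
\end{rmq}

\section{Appendix}

We use H\"ormander's estimate \cite{Hor} in the following form. Let $P=\frac12\sum_{i\ge1}Y_i^2+Y_0+c$ satisfy \eqref{H}, and let $\chi,\chi'$ be cutoffs with $\chi'=1$ near the support of $\chi$. There is $\epsilon_0>0$ such that, for all real $l,l'$,
\begin{equation}\label{sub}
\|\chi f\|_{H^{l+\epsilon_0}}\le C\big(\|\chi'Pf\|_{H^l}+\|\chi'f\|_{H^{l'}}\big),
\end{equation}
the left side being finite whenever the right side is. The constants are uniform over families whose coefficients are bounded in $C^\infty$ and whose brackets up to a fixed length span uniformly (see the appendix of \cite{CHT}, or \cite{Str}).

\subsection{Proof of Lemma \ref{priv} and Theorem \ref{thm1}}

\begin{proof}[Proof of Lemma \ref{priv}]
The $l$-th derivative of $t\mapsto f(\varphi_x(tu))$ at $0$ is $(\sum u_iX^{J_i})^lf(x)$. So $\partial^\beta(f\circ\varphi_x)(0)$ is obtained by applying to $f$, at $x$, the symmetrised product of the $X^{J_i}$ taken $\beta_i$ times each.

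We claim that $f\mapsto X^{K_1}\cdots X^{K_l}f(x)$ is a linear combination of these functionals with $w(\beta)\le\sum_j\|K_j\|$. Argue by induction on $l$. Permuting the factors changes the product by products of $l-1$ brackets of the same total order. The leftmost factor enters only through its value at $x$. It can therefore be replaced by a combination, with constant coefficients, of the $X^{J_i}$ of no greater order. Bringing each factor to the left in turn, we reduce to products of the $X^{J_i}$, and then to symmetrised products.

By the claim, $\partial^\gamma(X^Ju_i)(0)$ is a combination of the numbers $\partial^\beta u_i(0)$ with $w(\beta)\le w(\gamma)+\|J\|$. These all vanish if $w(\gamma)-w_i<-\|J\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We work in the chart with germs of distributions at $0$, and write $\equiv$ for equality modulo smooth functions. Put $h=G(x,\varphi_x(\cdot))$, so that $\Op^*h=-\delta_0/J_x(0)$. We have
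\begin{equation}\label{adj}
\Op^*=\frac12\sum_{i\ge1}X_i^2-X_0+\sum_{i\ge1}b_iX_i+c
\end{equation}
with smooth $b_i$ and $c$. By Lemma \ref{priv}, the Taylor series of $\Op^*$ is $\sum_{k\ge0}L_k$, with $L_k$ of degree $k-2$ and $L_0=\frac12\sum\hat X_i^2-\hat X_0$. The $\hat X_j$ are divergence free, as their divergences are polynomials of negative degree. So $L_0$ is the transpose of $\hat\Op$.

Let $E=\sum w_iu_i\partial_i$. For an integer $s$, let $\mathcal H_s$ be the space of germs $f$ that are smooth off $0$ and satisfy $(E-s)f\equiv0$. For example $\delta_0\in\mathcal H_{-Q}$.

\emph{Step 1: $L_k\mathcal H_s\subset\mathcal H_{s+k-2}$, and $L_0$ maps $\mathcal H_s$ onto $\mathcal H_{s-2}$.}
The inclusion follows from $(E-s-k+2)L_k=L_k(E-s)$. For $l\ge0$ and test functions $\phi$ supported in a small enough ball, \eqref{sub} gives $\|\phi\|_{H^l}\le C\|\hat\Op\phi\|_{H^l}$, since the term $\|\phi\|_{L^2}$ can be absorbed. By the Hahn--Banach theorem, $L_0f=f'$ is solvable for every germ $f'$. If $f'\in\mathcal H_{s-2}$, then $L_0(E-s)f\equiv0$, and $f\in\mathcal H_s$ by hypoellipticity.

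\emph{Step 2: if $s>-Q$ and $f\in\mathcal H_s$, then $f\equiv a+p\log|u|$, with $a$ and $p$ homogeneous of degree $s$ and $p$ a polynomial.}
Write $(E-s)f=\psi_1+p+\psi_2$, where $p$ is the Taylor component of degree $s$ and $\psi_1$ is the sum of those of lower degree. Then $\psi_1$ is the image under $E-s$ of a polynomial. Also $\psi_2$ is the image of the smooth function $\int_0^1t^{-s-1}\psi_2(T_tu)\,dt$, and $p$ is the image of $p\log|u|$. Subtracting these from $f$ leaves a distribution $a$ with $(E-s)a=0$. Off $0$ it is a homogeneous function of degree $s>-Q$, which is locally integrable. It equals this function, because the eigenvalues of $E$ on distributions supported at $0$ are at most $-Q$.

\emph{Step 3: the expansion.}
By Steps 1 and 2 we can choose successively $f_k=a_k+p_k\log|u|\in\mathcal H_{2-Q+k}$ such that
\begin{equation}\label{rec}
L_0f_0\equiv-\delta_0/J_x(0),\qquad L_0f_k\equiv-\sum_{j=1}^kL_jf_{k-j}\quad(k\ge1).
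\end{equation}
Put $R_M=h-\sum_{k\le M}f_k$. Then
\[
\Op^*R_M\equiv-\sum_{k\le M}\big(\Op^*-L_0-\dots-L_{M-k}\big)f_k .
\]
By Taylor's formula, the right side is a finite sum of smooth multiples of terms $u^\gamma\partial^\beta f_k$ with $w(\gamma)-w(\beta)\ge M-k-1$. Such a term is annihilated by $(E-s)^2$ for some $s\ge M+1-Q$. By the eigenvalue argument of Step 2 it is a function $a'+a''\log|u|$, with $a',a''$ homogeneous of degree $s$ and smooth off $0$. It is therefore of class $C^l$ when $s>\nu l$.

By \eqref{sub} and Sobolev embedding, $R_M$ is of any prescribed class $C^l$ once $M$ is large. Its Taylor polynomial of order $l$ does not depend on $M$ for large $M$, since the $f_k$ then vanish to high order. Add the homogeneous components of these Taylor polynomials to the $a_k$ of the same degree. Taylor's formula for $R_M$, with $M$ large, now gives \eqref{exp} at every order.

\emph{Step 4: the logarithms.}
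A polynomial of negative degree is zero, so $p_k=0$ for $k<Q-2$. Let $\iota u=((-1)^{w_i}u_i)_i$. This map preserves $|u|$ and $\delta_0$, and $L_j(f\circ\iota)=(-1)^j(L_jf)\circ\iota$. By \eqref{rec}, hypoellipticity and induction, $f_k\circ\iota\equiv(-1)^kf_k$. Apply $E-s$ with $s=2-Q+k$, and compare the Taylor components of degree $s$. This gives $p_k\circ\iota=(-1)^kp_k$. But $p_k\circ\iota=(-1)^{s}p_k$ by homogeneity. So $p_k=0$ when $Q$ is odd.

\emph{Step 5: the leading term.}
Let $Q\ge3$, so that $p_0=p_1=0$. The distribution $L_0a_0+\delta_0/J_x(0)$ is smooth and homogeneous of degree $-Q$, hence zero. The occupation density of $v^\eps$ is $\eps^{Q-2}(J_xh)\circ T_\eps$, which converges in $L^1_{\rm loc}$ to $J_x(0)a_0$. By Fatou's lemma the occupation measure $g$ of $(u_t)$ is locally finite. By scaling it is homogeneous of degree $2-Q$.

For a test function $\phi$, the map $t\mapsto\E|\phi(u_t)|$ is integrable. So It\^o's formula gives $\int\hat\Op\phi\,dg=-\phi(0)$, that is, $L_0g=-\delta_0$. Hence $g-J_x(0)a_0$ is smooth and homogeneous of negative degree, and so it vanishes. Now \eqref{rate} follows from \eqref{exp} with $M=2$.
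\end{proof}

\subsection{Proof of Proposition \ref{apriori}}\label{appB}

We use the scaling theorem of Nagel, Stein and Wainger \cite{NSW}, in the form given in \cite[\S7.1]{SS} and \cite[Chapter 3]{Str}. It needs no assumption on the ranks of the brackets. For $y$ near $x$ and small $r$, it states the following, with constants independent of $y$ and $r$.
\begin{itemize}
\item $\rho$ is a metric inducing the usual topology, and $V(y,2r)\le CV(y,r)$.
\item There is a smooth embedding $\Phi$ of the Euclidean unit ball $\mathbb B$ with $\Phi(0)=y$ and $D(y,cr)\subset\Phi(\mathbb B)\subset D(y,r)$.
\item The fields $Y^J=r^{\|J\|}\Phi^*X^J$, $\|J\|\le\nu$, are bounded in each $C^k(\mathbb B)$, and at each point some $n$ of them have determinant at least $c$ in absolute value.
\end{itemize}
The first item gives (P1). Since the $Y^J$ are bounded, pulling back the paths that define $\rho$ gives, after decreasing $c$,
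\begin{equation}\label{pull}
\|\Phi^{-1}(z)\|\le C\rho(y,z)/r\qquad\text{for }z\in D(y,cr).
\end{equation}
For smooth $b$ we have $Y^J(b\circ\Phi)=r^{\|J\|}(X^Jb)\circ\Phi$, so $b\circ\Phi$ is bounded in each $C^k$. By \eqref{adj}, the operators $r^2\Phi^*\Op$ and $r^2\Phi^*\Op^*$ therefore form a family for which \eqref{sub} is uniform.

\emph{Proof of {\rm(P4)}.} By \eqref{sub}, the gradient of $f\circ\Phi$ on $\frac12\mathbb B$ is at most $C\sup|f|$. With \eqref{pull} this gives (P4), with $\alpha=1$, when $\rho(y,z)/r$ is small. Otherwise (P4) is trivial.

\emph{Proof of {\rm(P2)}.} Let $P=\frac12\sum Y_i^2+Y_0$ be one of the rescaled operators, without its term of order zero. Every bracket of bounded length is at most $C\max_{i\ge0}\|Y_i(0)\|$ at $0$, so this maximum is at least some $c_0>0$. Fix a small $c_1>0$.
\begin{itemize}
\item If $\|Y_i(0)\|\le c_1$ for all $i\ge1$, let $\psi$ be the linear coordinate in the direction of $Y_0(0)$. Then $P\psi(0)\ge c_0-Cc_1\ge c_0/2$.
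\item Otherwise, let $\psi$ be the square of the linear coordinate in the direction of some $Y_i(0)$, $i\ge1$, of length greater than $c_1$. Then $P\psi(0)\ge c_1^2$.
\end{itemize}
In both cases $\psi(0)=0$, and $P\psi$ is bounded below by a positive constant on a ball of fixed radius. Dynkin's formula bounds the mean exit time from this ball, and killing only shortens it. By \eqref{pull} we obtain (P2), after replacing $r$ by a constant multiple.

This argument also shows that a small $U$ satisfies the assumption of Section \ref{sec2}. Moreover, applied to $\Op^*$ at $y=x$ and one fixed scale, it gives $\psi$ with $\psi(x)=0$ and $\Op^*\psi(x)>0$. For large $K$, the function $1-K\psi$ is positive near $x$ and satisfies $\Op^*(1-K\psi)<0$ there. So the density $(1-K\psi)\,dy$ satisfies the assumption of Section \ref{sec3}.

\emph{Proof of {\rm(P3)}.} Transport a fixed cutoff on $\mathbb B$ by the map $\Phi$ at scale $Ar$. By \eqref{pull}, for $A$ large we get $\phi\in C_c^\infty(D(y,Ar))$, equal to $1$ on $D(y,r)$, with $|\Op\phi|+|\Op^*\phi|\le Cr^{-2}$. By (D3), the mass of $\mu_F^\Omega$ is
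\[
\int\phi\,d\mu^\Omega_F=-\int e_F^\Omega\,\Op^*\phi\,dz\le Cr^{-2}V(y,Ar).
\]
Now use (P1). The dual bound is proved in the same way.

\emph{Proof of {\rm(P5)} and of the last assertion.} The path $t\mapsto\varphi_x(tu)$ shows that $\rho(x,\varphi_x(u))\le C|u|$. Conversely, by Lemma \ref{priv} the fields $\eps^{\|J\|}X^J$, read in the chart $\varphi_x\circ T_\eps$, are bounded on $\{|u|\le1\}$ uniformly in $\eps$. So a path from $x$ that is admissible for the radius $c\eps$ cannot reach $\{|y|_x=\eps\}$, if $c$ is small. Hence $\rho(x,y)$ and $|y|_x$ are comparable, and $V(x,r)\le Cr^Q$.

The bound on $h$ near $x$ now follows from Theorem \ref{thm1}. Finally, apply (D2) with $z=x$ and $F$ a small closed ball around $x$. It shows that $h\le\sup_{\partial F}h$ outside $F$. \qed

\end{document}
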